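\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\srs}{\textup{\textsf{srs}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Periodic surfaces of genus three: the gyroid minimizes area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the gyroid by a variational problem in which the lattice is
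free. Consider the triply periodic surfaces of genus three, minimal or not,
whose two sides are exchanged by a point reflection and whose normals are
isotropic. For a given spacing of the lattice planes, the gyroid is the
unique such surface of least area per volume. Two sharp inequalities
without the isotropy assumption single out the gyroid among all embedded
triply periodic minimal surfaces of genus three, and among all stable ones.
The proof locates the extremal zero of Riemann's theta constant.
\end{abstract}

\maketitle

\section{Introduction}

Among the triply periodic interfaces formed by lipids and block copolymers,
Schoen's gyroid~\cite{Schoen,GBW} is particularly common. Each of its two
labyrinths retracts to an \srs\ network. Alex and
Grosse-Brauckmann~\cite{AGB} proved that this network is the shortest of all
triply periodic networks: the length and the volume of a fundamental domain
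satisfy $L^3/V\ge27/\sqrt2$, whatever the lattice. They studied networks as
a model for surfaces, and regarded a comparison of the gyroid with arbitrary
surfaces and lattices as out of reach. We take up the surface problem:
\emph{Is the gyroid the solution of a variational problem for surfaces in
which the lattice is not prescribed?}

We give a positive answer for genus three, the least possible genus. Let
$\Sigma$ be a triply periodic surface with lattice~$\Lambda$ and unit
normal~$N$. Let $A$ be the area of $\Sigma/\Lambda$ and $V$ the volume of
$\R^3/\Lambda$. As the unit of length we use the largest spacing
\[
  d:=1/\min\{|e|:e\in\Lambda^*\setminus\{0\}\}
\]
of a family of lattice planes. This is the wavelength of the first Bragg
reflection of~$\Lambda$. We call $\Sigma$ \emph{balanced} if a point
reflection exchanges its two sides. We call it \emph{isotropic} if its
\emph{tension tensor}
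\[
  S:=\int_{\Sigma/\Lambda}(I-N\otimes N)\,dA,\qquad \tr S=2A,
\]
is a multiple of the identity. Equivalently, $A^3/V^2$ is stationary under
linear deformations of space. Cubic symmetry implies isotropy, but we assume
no rotational symmetry. Let $K$ and $K'$ be the complete elliptic integrals
of the first kind with moduli $1/2$ and $\sqrt3/2$, and set
\[
  \gamma:=K/K'+K'/K=2.0609625\ldots
\]

\begin{maintheorem}\label{thm:A}
An isotropic balanced triply periodic surface of genus three satisfies
\[
  \frac AV\ \ge\ \frac{3\gamma}{2\sqrt2}\,\frac1d\ =\ \frac{2.1859\ldots}{d}\,.
\]
Equality holds exactly for the gyroid, with its body-centred cubic lattice.
\end{maintheorem}

The competitors need not be minimal surfaces, and uniqueness is up to
similarity. The contest is close: the Schwarz $D$ and $P$ surfaces have
$Ad/V\approx2.216$ and $2.345$. Neither adjective can be omitted. Thin tubes
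around the \srs\ network are isotropic and have arbitrarily small area.
Parallel planes at distance $d/2$, joined symmetrically by thin necks, are
balanced and have $Ad/V$ close to~$2$.

Theorem~\ref{thm:A} is a special case of a result that does not assume
isotropy. Let $s$ be the largest eigenvalue of~$S$, so that $s/V$ is the
largest principal stress exerted by a unit surface tension. Let $\mu$ be the
least energy $\int_{\Sigma/\Lambda}|df|^2$ of a function on~$\Sigma$ with
$f(x+\lambda)=f(x)+\langle e,\lambda\rangle$ for all $\lambda\in\Lambda$ and
some $e\in\Lambda^*\setminus\{0\}$. This is the conductance of $\Sigma$
across its weakest family of lattice planes.

\begin{maintheorem}\label{thm:B}
A balanced triply periodic surface of genus three satisfies
\begin{equation}\label{eq:B}
  \frac sV\ge\frac{\gamma}{\sqrt2}\,\frac1d
  \qquad\text{and}\qquad
  \frac{A^3}{V^2}\ge\frac{27\gamma^2}{16}\,\mu .
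\end{equation}
In each inequality, equality holds exactly for the gyroid. In particular,
this applies to every embedded triply periodic minimal surface of genus
three, and to every embedded triply periodic minimal surface, of any genus,
that is stable under volume preserving variations in $\R^3/\Lambda$.
\end{maintheorem}

One might try to parameterize the minimal surfaces of genus three and compare
them, but this leads to transcendental period problems. We use only the
conformal structure. In a suitable homology basis, the period matrix
$\tau=X+iY$ of a balanced surface is a zero of
\[
  \theta(\tau):=\sum_{n\in\Z^3}e^{\pi i\tau[n]},\qquad \tau[n]:=n^{\top}\tau n,
\]
and $Y^{-1}$ bounds $S$ from below (Proposition~\ref{prop:period}). It remains
to decide how large $Y$ can be at a zero. Let
\[
  \delta(Y):=\det Y\cdot\min_{e\in\Z^3\setminus\{0\}}Y^{-1}[e]
\]
be the least determinant of $Y$ on a sublattice of rank two. Let $Q$ be the
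$3\times3$ matrix with diagonal entries $3$ and all other entries $-1$, and
put $\zeta_0:=K'/(2K'-2iK)$ and $\tau_0:=\zeta_0Q$.

\begin{maintheorem}\label{thm:C}
If $\theta(\tau)=0$, then $\delta(\im\tau)\le2/\gamma^2$. Equality holds
exactly if $\tau$ or $-\bar\tau$ equals $U^\top\tau_0U+M$, where
$U\in GL_3(\Z)$ and $M$ is symmetric and integral with even diagonal.
\end{maintheorem}

For $\theta$ to vanish, the nonconstant terms must have phases close
to~$\pi$. The parallelogram law prevents the seven leading phases from being
$\pi$ simultaneously, and Section~\ref{sec:estimates} estimates the resulting
loss. Section~\ref{sec:bcc} treats the body-centred cubic lattice exactly. In
Section~\ref{sec:near}, a convexity argument reduces the lattices near it to
nine matrices. Section~\ref{sec:far} deals with all other lattices. The
decimal inequalities in these sections are evaluations of explicit elementary
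expressions, rounded in the safe direction.

The earlier optimality results known to us are local, numerical, or prescribe
a space group. Ross~\cite{Ross} proved stability for $P$, $D$ and the gyroid.
Ros obtained isoperimetric inequalities for given crystallographic
groups~\cite{Ros04} and showed that stable surfaces have genus at most
three~\cite{Ros07}. Schr\"oder-Turk, Fogden and Hyde~\cite{SFH} compared the
gyroid numerically with explicit families. Chen~\cite{Chen} recently proved
that $P$ and $D$ locally minimize the variance of Gauss curvature; his
argument leaves the gyroid open. Several of our tools are known. Theta
characteristics were applied to periodic minimal surfaces by
Pirola~\cite{Pirola}, and Ejiri~\cite{Ejiri} studied the energy as a function
of the period matrix. Lemma~\ref{lem:convex} is a variant of the convexity of
the complementary components of an amoeba~\cite{GKZ}. Theorem~\ref{thm:C} is
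in the spirit of the bounds of Buser and Sarnak~\cite{BS} for period lattices.

We do not know whether Theorem~\ref{thm:A} holds in higher genus, or with
balance weakened to equal volumes on the two sides. Our method does not
address the variance of Gauss curvature.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Balanced surfaces and their period matrices}\label{sec:surfaces}

\begin{definition}
A \emph{triply periodic surface} with lattice $\Lambda$ is a smooth,
connected, properly embedded surface $\Sigma\subset\R^3$ such that $\Lambda$
preserves each of the two components of $\R^3\setminus\Sigma$. Its
\emph{genus} is that of the closed surface $\Sigma/\Lambda$.
\end{definition}

Since $\Sigma$ is connected, the period map $H_1(\Sigma/\Lambda,\Z)\to\Lambda$
is onto. Since $\Sigma/\Lambda$ bounds, $\int dx_i\wedge dx_j=0$. So the
$dx_i$ span a three-dimensional subspace of $H^1$ on which the cup product
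vanishes, and the genus is at least three. In genus three, the kernel of the
period map is therefore Lagrangian.

\begin{proposition}\label{prop:period}
Let $\Sigma$ be balanced of genus three. There is a symplectic homology basis
$\alpha_j,\beta_j$ such that the $\alpha_j$ have period zero, the periods of
the $\beta_j$ are the columns of a basis matrix $B$ of $\Lambda$, and the
period matrix $\tau=X+iY$ satisfies
\begin{equation}\label{eq:period}
  \theta(\tau)=0,\qquad S\ge BY^{-1}B^\top,\qquad \mu=\delta(Y)/\det Y .
\end{equation}
If $S=BY^{-1}B^\top$, then the coordinate functions are harmonic on $\Sigma$.
\end{proposition}

\begin{proof}
Let $x\mapsto-x$ be the point reflection. It has eight fixed points in
$\R^3/\Lambda$. They lie on $\Sigma/\Lambda$ because the sides are exchanged.
Hence $\Sigma/\Lambda$ is hyperelliptic, and its Weierstrass points are the
points of $\frac12\Lambda/\Lambda$.

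We recall some classical facts~\cite{Mumford71},
\cite[Ch.~IIIa]{Mumford}. The group $H_1(\Sigma/\Lambda,\Z/2)$ consists of the
even sets $P$ of Weierstrass points, modulo complements. A pair corresponds
to the loop formed by a path joining its points and the reflected path. Theta
characteristics correspond bijectively to quadratic refinements $q$ of the
intersection form. In genus three, the hyperelliptic line bundle is a theta
characteristic with $h^0=2$, and its form is $q(P)=|P|/2\bmod2$. By Riemann's
theorem, $\theta(\tau)=0$ if the characteristic with
$q(\alpha_j)=q(\beta_j)=0$ for all $j$ has a nonzero section.

The pair $\{p,p'\}$ has period $2(p'-p)\notin2\Lambda$. Thus every nonzero
class in the kernel of the period map modulo~$2$ has $|P|=4$, and $q$ vanishes
on this kernel. Extend a basis $\alpha_j$ of the integral kernel to a
symplectic basis. Replace $\beta_j$ by $\beta_j+\alpha_j$ whenever
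$q(\beta_j)=1$. Then $\theta(\tau)=0$.

Let $\omega_j$ be the normalized holomorphic forms. The harmonic forms with
vanishing $\alpha$-periods are the forms $\sum c_j\im\omega_j$ with
$c\in\R^3$. They have $\beta$-periods $Yc$ and energy $Y[c]$. Hence a closed
form with $\alpha$-periods zero and $\beta$-periods $e$ has energy at least
$Y^{-1}[e]$, with equality only if it is harmonic. This gives the formula
for~$\mu$. The form $d\langle v,x\rangle$ has energy $S[v]$ and
$\beta$-periods $B^\top v$, which gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}, assuming
Theorem~\ref{thm:C}]
The function $\delta$ is monotone and homogeneous of degree two, and
$\delta(B^\top B)=V^2/d^2$. By \eqref{eq:period} we have $Y\ge B^\top B/s$, so
\[
  \frac{V^2}{s^2d^2}\le\delta(Y)\le\frac2{\gamma^2}
  \qquad\text{and}\qquad
  \Bigl(\frac{2A}3\Bigr)^3\ge\det S\ge\frac{V^2}{\det Y}
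  =\frac{V^2\mu}{\delta(Y)}\ge\frac{\gamma^2V^2\mu}2 .
\]
This proves \eqref{eq:B}. An isotropic surface has $s=2A/3$, which gives the
inequality of Theorem~\ref{thm:A}.

Suppose that equality holds in one part of \eqref{eq:B}. After changing the
homology basis and perhaps the orientation, $\tau=\tau_0$. We claim that
$sI=S=BY^{-1}B^\top$. For the second inequality this follows from the chain
above. For the first, note that $Y$ has determinant $\delta(Y)$ on each of the
three coordinate planes. The form $B^\top B/s\le Y$ has at least this
determinant there. So the two forms agree on these planes, hence everywhere,
and the claim follows.

Thus $B^\top B$ is a multiple of $Q$, and the embedding is the harmonic map
$BY^{-1}\im\int\omega$. By Torelli's theorem, $\tau_0$ determines the marked
Riemann surface, up to the sign of the marking. So any two surfaces attaining
equality are similar.

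The gyroid is balanced of genus three, and isotropic by its cubic symmetry.
If its cubic cell has edge~$1$, then $V=1/2$ and $d=1/\sqrt2$, and the area in
the cubic cell is $2A=3\gamma/2=3.0914\ldots$ \cite{Schoen,GK,SG}. Its
coordinates are harmonic, so $\mu=2s=\gamma$. Hence it attains equality
throughout.

Finally, Meeks~\cite{Meeks} showed that a triply periodic minimal surface of
genus three is invariant under the reflection in a flat point, and that this
reflection preserves the Gauss map. It therefore exchanges the sides. A stable
surface in $\R^3/\Lambda$ has genus at most three by~\cite{Ros07}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimates for the theta constant}\label{sec:estimates}

The rest of the paper proves Theorem~\ref{thm:C}. We set
\begin{gather*}
  u:=\im\zeta_0=\frac1{2\gamma}=0.2426051\ldots,\qquad k:=\pi u=0.762166\ldots,\\
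  \delta_0:=8u^2=\frac2{\gamma^2}=0.470858\ldots
\end{gather*}
Call a positive definite $Y$ \emph{admissible} if $\theta(X+iY)$ is not a
negative real number for any~$X$. Call it \emph{strictly admissible} if
$\re\theta(X+iY)>0$ for all~$X$. In that case $Y-\varepsilon I$ is admissible
for small $\varepsilon>0$, since $\theta$ is periodic in~$X$.

\begin{lemma}\label{lem:convex}
If $Y$ is a convex combination of admissible matrices $Y_j$, then
$\theta(\tau)\ne0$ whenever $\im\tau-Y$ is positive definite.
\end{lemma}

\begin{proof}
Fix $c>0$. The values of $\theta$ on $\{\im\tau=Y_j\}$ form a compact set $C$
that misses the negative axis. By Runge's theorem there is a polynomial $p$
with $|p(-c)|>\max_C|p|$. For $H>0$ the function
$z\mapsto p(\theta(X+iY_j+zH))$ is bounded and holomorphic in the upper half
plane, so it is bounded by $\max_C|p|$. Hence $1/(\theta+c)$ is holomorphic on
the tube over $\bigcup_j\{Y'>Y_j\}$. This union is open and connected. By
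Bochner's tube theorem~\cite[Thm.~2.5.10]{Hormander}, the function extends to
the tube over the convex hull. On that tube $\theta$ omits all negative
numbers. Being an open map, it omits~$0$.
\end{proof}

\subsection*{Coordinates}
Every three-dimensional lattice has an obtuse superbase~\cite{CS}. This means
a basis $v_1,v_2,v_3$ which, together with $v_0=-v_1-v_2-v_3$, satisfies
$Y(v_i,v_j)\le0$ for $i\ne j$. We identify the lattice with the integer
triples whose entries have equal parity, by
\[
  v_0=(1,1,1),\quad v_1=(1,-1,-1),\quad v_2=(-1,1,-1),\quad v_3=(-1,-1,1).
\]
Then $s_j:=v_0+v_j$ is twice the $j$-th unit vector. We write
\[
  Y[n]=\frac u2\,Z[n],\qquad
  Z=\begin{pmatrix}a_1&b_3&b_2\\b_3&a_2&b_1\\b_2&b_1&a_3\end{pmatrix},\qquad
  T:=\tr Z,\quad\Delta:=\det Z,
\]
and apply the word admissible to $Z$ as well. The matrix $\im\tau_0$
corresponds to $Z=2I$. Permutations of the indices and sign changes of two of
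the $b_j$ are induced by lattice automorphisms. We call them
\emph{symmetries}. Up to symmetries,
\[
  Y[v_0]=u\bigl(\tfrac T2+b_1+b_2+b_3\bigr),\quad Y[s_1]=2ua_1,\quad
  Y[s_2\pm s_3]=2u(a_2+a_3\pm2b_1).
\]
Obtuseness means $2|b_j|\le T-2a_j$.

The dual lattice consists of the vectors $e/2$, where $e\in\Z^3$ has even
sum. With $F:=\adj Z$ we have $\det Y=2u^3\Delta$, and $\delta(Y)\ge\delta_0$
means that $F[e]\ge8$ for all such $e\ne0$. For $e_1^\pm=(0,1,\pm1)$, and
likewise for $e_2^\pm$ and $e_3^\pm$,
\begin{equation}\label{eq:F}
  F[e_1^\pm]=a_1(T-a_1)\mp2a_1b_1-(b_2\mp b_3)^2 .
\end{equation}
Moreover $2Z=\sum_{j,\pm}(T/2-a_j\pm b_j)\,e_j^\pm\otimes e_j^\pm$. The
coefficients are nonnegative and sum to~$T$, and $\tr(ZF)=3\Delta$. Hence
$\delta(Y)\ge\delta_0$ implies
\begin{equation}\label{eq:constraints}
  T-2|b_j|\ge\max\{2a_j,\ a_j+8/a_j\},\qquad \Delta\ge4T/3 .
\end{equation}

Let $\Theta:=\theta(iY)$, and let $\lambda\le4.91$ be an upper bound for the
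absolute row sums of~$Z$. Poisson summation gives
\begin{equation}\label{eq:poisson}
  \Theta\le(2u^3\Delta)^{-1/2}
  \Bigl(\sum_{|e|^2\le4}e^{-\pi\gamma F[e]/\Delta}+26\,e^{-6\pi\gamma/\lambda}\Bigr).
\end{equation}
Here we used $F[e]/\Delta\ge|e|^2/\lambda$ for the remaining vectors. There
are $24,12,24,\ldots$ of them with $|e|^2=6,8,10,\ldots$

\subsection*{The loss}
Put $\varphi(n):=\pi X[n]$ and $w(n):=2e^{-\pi Y[n]}$. Summing over the pairs
$\pm n\ne0$, we have
\begin{equation}\label{eq:loss}
  \re\theta(X+iY)=2-\Theta+E,\qquad E:=\sum w(n)\bigl(1+\cos\varphi(n)\bigr).
\end{equation}
So $Y$ is strictly admissible if the \emph{loss} $E$ exceeds $\Theta-2$ for
all~$X$. Define $x_i,y_j\in[-\pi,\pi]$ by $\varphi(v_i)\equiv\pi-x_i$ and
$\varphi(s_j)\equiv\pi+y_j$ modulo~$2\pi$. Every quadratic form satisfies
$\sum\varphi(v_i)=\sum\varphi(s_j)$, so
\begin{equation}\label{eq:ring}
  x_0+x_1+x_2+x_3+y_1+y_2+y_3\equiv\pi\pmod{2\pi}.
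\end{equation}
The vectors $v_i$ and $s_j$ contribute $w\cdot(1-\cos x_i)$ and
$w\cdot(1-\cos y_j)$ to~$E$. By the parallelogram law, $v_i-v_l$ contributes
$w\cdot(1-\cos(2x_i+2x_l+y_j))$, where $v_i+v_l=\pm s_j$. Write
\[
  \xi:=x_0+x_1,\qquad\xi':=x_2+x_3,\qquad\eta:=y_2+y_3 .
\]
By \eqref{eq:ring}, the vectors $s_1$, $s_2-s_3=v_2-v_3$ and
$s_2+s_3=v_0-v_1$ together contribute
\begin{multline}\label{eq:class}
  w(s_1)\bigl(1+\cos(\xi+\xi'+\eta)\bigr)
  +w(s_2-s_3)\bigl(1+\cos(\xi-\xi'+\eta)\bigr)\\
  +w(s_2+s_3)\bigl(1+\cos(-\xi+\xi'+\eta)\bigr).
\end{multline}
For positive numbers $\Omega,R,W$ we define
\[
  \Phi(\Omega,R,W):=\min_{0\le\rho\le\pi}
  \Bigl(\Omega(1+\cos\rho)+\max_{0\le t\le0.7W}\bigl(t\rho-0.525Rt^2\bigr)\Bigr).
\]
This function is increasing and homogeneous of degree one in
$(\Omega,1/R,W)$. In all our evaluations the minimum is attained at the only
$\rho\in(0,\pi)$ with $\Omega\sin\rho=\min\{\rho/(1.05R),\,0.7W\}$.

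\begin{lemma}\label{lem:loss}
Let $\Omega\le w(s_1)+w(s_2-s_3)+w(s_2+s_3)$.

\textup{(i)} Suppose that the six weights $w$ of $v_0,\dots,v_3,s_2,s_3$ are
at least $W$, and that their reciprocals have sum at most $R$. Then
$E\ge\Phi(\Omega,R,W)$.

\textup{(ii)} Suppose this only for the four weights of $v_0,v_1,s_2,s_3$.
Suppose also that $w(s_1)=w(s_2-s_3)$, $w(s_2+s_3)\le0.004$ and
$1/r\ge2w(s_1)+0.05$, where $r:=1/w(v_2)+1/w(v_3)$. Then
$E\ge\Phi(\Omega,R,W)-0.0002$.
\end{lemma}

\begin{proof}
On $[0,\pi]$, the function $cx-1+\cos x$ is largest at $\arcsin c$ or
at~$\pi$. This gives
\begin{equation}\label{eq:legendre}
  1-\cos x\ge c|x|-0.525c^2\qquad\text{for }|x|\le\pi,\ 0\le c\le0.7 .
\end{equation}
(i) Let $\rho$ be the smaller of $\pi$ and the sum of the absolute values of
the six angles. By \eqref{eq:legendre} with $c=t/w$, the six vectors
contribute at least $t\rho-0.525Rt^2$. The expression \eqref{eq:class} is at
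least $\Omega(1+\cos\rho)$.

(ii) Put $\sigma:=|1-e^{i\xi'}|\le|1-e^{ix_2}|+|1-e^{ix_3}|$. By the
Cauchy--Schwarz inequality, $v_2$ and $v_3$ contribute at least
$\sigma^2/(2r)$. Replacing $\xi'$ by $0$ increases \eqref{eq:class} by at most
$w(s_1)\sigma^2+w(s_2+s_3)\sigma$. Since
$0.025\sigma^2-0.004\sigma\ge-0.0002$, we may argue as in (i) with the other
four angles.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The body-centred cubic lattice}\label{sec:bcc}

In our coordinates $\tau_0[n]=\zeta_0|n|^2$. Write $\tau_0=X_0+iY_0$.

\begin{proposition}\label{prop:bcc}
We have $\theta(\tau_0)=0$. If $\theta(X+iY_0)$ is real and nonpositive, then
$X$ differs from $\pm X_0$ by a form with even values on the lattice. In
particular, $Y_0$ is admissible.
\end{proposition}

\begin{proof}
Let $q=e^{\pi i\zeta_0}$, so that $|q|=e^{-k}$ and $\arg q=0.97501\ldots$ In
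terms of Jacobi's functions,
\[
  \theta(\tau_0)=\theta_3(4\zeta_0)^3+\theta_2(4\zeta_0)^3
  =1+8q^3+6q^4+12q^8+24q^{11}+8q^{12}+\cdots
\]
The modular function $\theta_2^4/\theta_3^4$ equals $1/4$ at $z=iK'/K$. So it
equals $4$ at $z/(z+1)=2\zeta_0$, and $\theta_4^2/\theta_3^2=\pm i\sqrt3$
there. Landen's transformation gives
$\theta_2^2/\theta_3^2=e^{\mp2\pi i/3}$ at $4\zeta_0$. Thus $\theta(\tau_0)$
is either $0$ or $2\theta_3(4\zeta_0)^3$. The latter has modulus greater
than~$1$, and the series excludes it.

The series also gives $\sum_n|n|^2q^{|n|^2}\approx-3.206-0.109i$. This is a
negative multiple of $e^{i\chi}$, where $0.03<\chi<0.035$. By cubic symmetry,
$\sum_nq^{|n|^2}n\otimes n$ is a real multiple of $e^{i\chi}I$. Therefore
$X_0$ is a critical point, with value zero, of
\[
  g(X):=\re\bigl(e^{-i\chi}\theta(X+iY_0)\bigr)
  =\cos\chi-\sum w(n)\cos\bigl(\varphi(n)-\pi-\chi\bigr).
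\]
The angles of $X_0$ are $x_i^0\approx0.2166$ and $y_j^0\approx0.7584$, and
their sum is~$\pi$.

Now let $\theta(X+iY_0)\le0$. Then $g(X)\le0$, and $E\le\Theta-2<0.131$ by
\eqref{eq:loss}. The weights for $|n|^2=3$ and $4$ are $0.20324\ldots$ and
$0.09484\ldots$ So all seven angles of $X$ have absolute value less than
$1.963$. By $1-\cos x\ge2x^2/\pi^2$ and the Cauchy--Schwarz inequality, their
absolute values have sum less than~$6$. The sum in \eqref{eq:ring} is thus
$\pm\pi$. After replacing $X$ by $-X$ if necessary, it is~$\pi$.

The differences $\dot x_i=x_i-x_i^0$ and $\dot y_j=y_j-y_j^0$ have total sum
zero. So there is a real quadratic form $\Xi$ with $\Xi[v_i]=-\dot x_i$ and
$\Xi[s_j]=\dot y_j$. The form $X-X_0-\Xi/\pi$ takes even values on the lattice.
Put $\psi_n\equiv\pi X_0[n]-\pi-\chi$ with $|\psi_n|\le\pi$. Taylor's formula
gives
\begin{equation}\label{eq:taylor}
  g(X)=\sum w(n)\,\Xi[n]^2\int_0^1(1-t)\cos\bigl(\psi_n+t\,\Xi[n]\bigr)\,dt .
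\end{equation}
For $n=v_i,s_j$ we have $|\psi_n|\le0.8$ and $|\psi_n+\Xi[n]|\le2$. The
integral is then at least $\int_0^1(1-t)\cos(0.8+1.2t)\,dt>0.17$. These seven
terms contribute at least $0.034|\dot x|^2+0.016|\dot y|^2$.

For all other $n$ the integral is at least $-1/2$. From
$|\dot x|^2=4(\tr\Xi)^2+16\sum_{i<j}\Xi_{ij}^2$ and
$|\dot y|^2=16\sum\Xi_{jj}^2$ one computes the sums of $\Xi[n]^2$ over the
pairs with $|n|^2=8,11,12$. They are
\[
  8|\dot x|^2+2|\dot y|^2,\qquad19|\dot x|^2+16|\dot y|^2,\qquad16|\dot x|^2,
\]
and the weights are less than $0.0045$, $0.00046$, $0.00022$. For
$|n|^2\ge16$ we use $\Xi[n]^2\le|n|^4(|\dot x|^2/8+|\dot y|^2/16)$ and
$\sum_{|n|^2\ge16}w(n)|n|^4<0.016$. Altogether these terms of
\eqref{eq:taylor} contribute at least $-0.026|\dot x|^2-0.009|\dot y|^2$.
Hence $g(X)\le0$ forces $\Xi=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
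\section{Lattices near the body-centred cubic lattice}\label{sec:near}

We replace the first constraint in \eqref{eq:constraints} by linear ones. The
function
\[
  h(a):=\max\{8.9425-1.5a,\ \ 8-a,\ \ 5.655,\ \ 2a\}
\]
has corners at $1.885$, $2.345$ and $2.8275$. By the inequality of the
arithmetic and geometric means, $h(a)\le\max\{2a,a+8/a\}$ for $a>0$. So a
matrix with \eqref{eq:constraints} and $T\le6.575$ lies in the polytope
\[
  \Pi:=\{Z:\ T\le6.575,\ \ 2|b_j|\le T-h(a_j)\text{ for }j=1,2,3\}.
\]
Let $m=m(T):=(8.9425-T)/1.5$. Table~\ref{tab} lists nine matrices. Their exact
entries are as follows. The diagonals of $Z_2$ and $Z_3$ are $(2.8275,m,m)$
and $(T/2,m,m)$. The matrices $Z_6$ and $Z_7$ have $T=6.575$ and $a_3=m$.
Except in $Z_7$, we have $2|b_j|=T-h(a_j)$. The other entries are exact as
printed.

\begin{table}[ht]
\centering\footnotesize\setlength{\tabcolsep}{3pt}
\begin{tabular}{l lll llr l llll}
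\toprule
&$a_1$&$a_2$&$a_3$&$b_1$&$b_2$&$b_3$&$\Theta-2<$&$\Omega$&$R$&$W$&$\Phi>$\\
\midrule
$Z_1$&2.345&1.885&1.885&.23&0&0&.1083&&&&\\
$Z_2$&2.8275&1.7471&1.7471&.3334&0&0&.0966&.0572&28.7&.139&.0977\\
$Z_3$&3.2518&1.6259&1.6259&0&0&0&.065&.0422&35.8&.167&.074\\
$Z_4$&2.345&2.345&1.701&.368&.368&0&.062&.0702&49.3&.056&.072\\
$Z_5$&2.8275&1.885&1.692&.37475&.14475&0&.070&.0564&39.5&.113&.080\\
$Z_6$&3.2875&1.7092&1.5783&0&.0981&0&.038&.0399&36.9&.147&.071\\
$Z_7$&2.8275&2.1692&1.5783&.46&.46&0&.077&.0553&37.7&.073&.082\\
$Z_8$&2.345&2.345&1.885&.46&.46&$-.23$&.031&.0697&54.3&.056&.067\\
$Z_9$&2.345&2.345&1.885&.46&.46&.23&0&&&&\\
\bottomrule
\end{tabular}
\medskip
\caption{Nine positive definite matrices. The bounds for $\Theta$ come from
\eqref{eq:poisson}. The last four columns refer to Lemma~\ref{lem:loss}(ii)
for $Z_2$ and $Z_7$, and to Lemma~\ref{lem:loss}(i) otherwise.}
\label{tab}
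\end{table}

\begin{lemma}\label{lem:hull}
The polytope $\Pi$ lies in the convex hull of $2I$ and the images of
$Z_1,\dots,Z_9$ under symmetries.
\end{lemma}

\begin{proof}
It suffices to consider the vertices of $\Pi$. Suppose first that
$T\le6.115$. The numbers $c_j:=a_j+T-8$ satisfy $c_j\ge2|b_j|$ and
$\sum c_j=4(T-6)\le0.46$. These inequalities define a simplex whose vertices
are $2I$ and the six images of $Z_1$.

For $T>6.115$, each pair $(a_j,b_j)$ lies in the polygon $2|b|\le T-h(a)$. The
corners of this polygon have
\[
  a\in\{m,\ 1.885,\ 2.345,\ 2.8275,\ T/2\},
\]
and exactly two constraints are active at each corner. A vertex of $\Pi$ needs
six active constraints. So if $T<6.575$, all three pairs are corners, and
$a_1+a_2+a_3=T$ is a linear equation for $T$. Its solutions in
$(6.115,6.575)$ are
\[
  (2.8275,m,m),\quad(T/2,m,m),\quad(2.345,2.345,m),\quad(2.8275,1.885,m).
\]
These give $Z_2,\dots,Z_5$.

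If $T=6.575$, then at least two pairs are corners and the third lies on the
boundary of the polygon. Consider the matrices with this trace and
\begin{equation}\label{eq:face}
  a_3=m,\quad b_3=0,\quad
  |b_j|\le\min\{0.46,\ T/2-a_j,\ 0.75(a_j-m)\}\quad(j=1,2).
\end{equation}
Let $a_1\ge a_2$. If $a_1\le2.8275$, such a matrix is a convex combination of
images of~$Z_7$. If $a_1\ge2.8275$, it is a convex combination of images of
$Z_6$ and~$Z_7$. This covers the vertices in which some $a_j$ equals~$m$. The
other vertices have diagonal
\[
  (2.345,2.345,1.885),\quad(2.805,1.885,1.885)\quad\text{or}\quad
  (2.8275,1.885,1.8625).
\]
The first diagonal gives $Z_8$ and $Z_9$. For the other two,
$|b_j|=0.75(a_j-m)$ for $j=2,3$. Keep $a_1$, $b_1$ and $a_2+a_3$ fixed and
preserve these two relations. Moving until $a_3=m$, or until $a_2=m$, exhibits
the vertex as a convex combination of two images of matrices~\eqref{eq:face}.
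\end{proof}

\begin{lemma}\label{lem:nine}
The matrices $Z_1,\dots,Z_9$ are strictly admissible.
\end{lemma}

\begin{proof}
For $Z_9$ we have $\Theta<2$. For $Z_2,\dots,Z_8$, Lemma~\ref{lem:loss} and
Table~\ref{tab} give $E>\Theta-2$. Part (ii) of that lemma applies to $Z_2$
and $Z_7$ because $2b_1=T-2a_1$, $w(s_1)<0.0269$, $w(s_2+s_3)<0.0036$ and
$r<9.2$.

For $Z_1$ we show that $E>0.11$. The weights have these lower bounds:
\[
\begin{array}{cccccc}
v_0,v_1&v_2,v_3&s_2,s_3&s_1&s_2-s_3&s_2+s_3,\ s_1\pm s_2,\ s_1\pm s_3\\
0.1632&0.2317&0.113&0.056&0.01287&0.00316
\end{array}
\]
Suppose that $E\le0.11$. Then $x_0,\dots,x_3,y_2,y_3$ lie in
$[-\pi/2,\pi/2]$, where $1-\cos$ is convex. So $v_0$ and $v_1$ contribute at
least $0.3264(1-\cos(\xi/2))$. This is at most $0.11$, and
$(1-\cos x)/x^2$ decreases, so the contribution is at least $0.0384\,\xi^2$.
In the same way the other two pairs contribute at least $0.0555\,\xi'^2$ and
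$0.0258\,\eta^2$.

The vectors $s_1\pm s_2$ and $s_1\pm s_3$ have angles $z=y_j+2x_i+2x_l$ with
$j,l\in\{2,3\}$ and $i\in\{0,1\}$. These four angles have sum
$2\eta+4\xi+4\xi'$. By \eqref{eq:legendre},
\[
  0.055\,|z|\le0.11+0.525\cdot0.055^2
  \Bigl(\frac1{0.113}+\frac4{0.1632}+\frac4{0.2317}\Bigr),
\]
so $|z|\le3.5$. In this range $1-\cos z\ge0.6z-0.19$.

Replacing $X$ by $-X$ if necessary, we assume that $\rho:=\xi+\xi'+\eta\ge0$.
Then $1+\cos\rho\ge2-0.6\rho-0.056\rho^2$. For the other two terms of
\eqref{eq:class} we use $1+\cos x\ge1.818-0.333x^2$ and
$1+\cos x\ge2-x^2/2$, which hold for all~$x$. We obtain
\begin{align*}
E\ge{}&0.0384\,\xi^2+0.0555\,\xi'^2+0.0258\,\eta^2
  +0.056\,(2-0.6\rho-0.056\rho^2)\\
&+0.01287\,\bigl(1.818-0.333(\rho-2\xi')^2\bigr)\\
&+0.00316\,\bigl(2-\tfrac12(\rho-2\xi)^2+1.2\eta+2.4\xi+2.4\xi'-0.76\bigr).
\end{align*}
The quadratic part of this polynomial in $(\xi,\xi',\eta)$ is diagonally
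dominant with positive diagonal. The minimum is attained near
$(0.641,0.252,1.117)$ and exceeds $0.111$. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The remaining lattices}\label{sec:far}

\begin{proposition}\label{prop:middle}
If $\delta(Y)\ge\delta_0$, $T\ge6.575$ and $\Delta\le9.85$, then $Y$ is
strictly admissible.
\end{proposition}

\begin{proof}
Order the indices so that $a_1\ge a_2\ge a_3$, and put $\sigma:=T-2a_1$. Let
$a_*$ be the smaller root of $a(T-a)=8$, and let $b_*:=T/2-\sqrt8$. By
\eqref{eq:constraints},
\[
  T\le7.3875,\qquad a_j\ge a_*,\qquad|b_j|\le b_*,\qquad|b_1|\le\sigma/2 .
\]
In this range $b_*<a_*<1.612$ and $-0.49<da_*/dT<0$.

\emph{The loss.} In Lemma~\ref{lem:loss}(i) we may take
$\Omega=2e^{-kT}(e^{k\sigma}+2e^{-k\sigma})$. By convexity,
\[
  \sum_{i=0}^3\frac1{w(v_i)}\le\tfrac12e^{kT/2}\bigl(e^{3kb_*}+3e^{-kb_*}\bigr),
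  \qquad
  \frac1{w(s_2)}+\frac1{w(s_3)}\le\tfrac12\bigl(e^{2ka_*}+e^{k(T+\sigma-2a_*)}\bigr).
\]
Since $a_*\le a_3\le a_2\le a_1$, the second sum is also at most the larger of
$e^{2kT/3}$ and $\frac12(e^{2ka_*}+e^{k(T-a_*)})$. We use this bound when
$\sigma\ge1.4$. For $W$ we use $Y[v_i]\le u(T/2+3b_*)$ and
$2a_2\le\min\{T+\sigma-2a_*,\,T-a_*\}$. At $T=6.575$ this yields
\[
\begin{array}{l|cccc}
&\Omega&R&W&\Phi>\\\hline
\sigma\le1&0.0376&50.1&0.057&0.0597\\
1\le\sigma\le1.4&0.0409&55.0&0.0534&0.0584\\
\sigma\ge1.4&0.0479&58.7&0.0455&0.0577
\end{array}
\]
Each exponent in the bounds for $1/\Omega$, $R$ and $1/W$ has derivative at
most $2k<1.53$ with respect to~$T$. By the homogeneity of~$\Phi$,
\begin{equation}\label{eq:Emiddle}
  E\ge0.0577\,e^{-1.53\,(T-6.575)} .
\end{equation}

\emph{The theta series.} We bound the nine values $F[e]$ with $0<|e|^2\le4$.
The four values $F[e_2^\pm],F[e_3^\pm]$ are at least~$8$. Their sum equals the
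sum of the three values $F[e_1^\pm]$ and $F[(2,0,0)]$, which is therefore at
least~$32$. From \eqref{eq:F} and $T/3\le a_1\le T/2$ we get
\[
  F[e_1^+]+F[e_1^-]\ge4T^2/9-4b_*^2\ge18.3 .
\]
Since $a_2+a_3=(T+\sigma)/2$ and $b_1^2\le a_*\sigma/2$,
\[
  F[(2,0,0)]=4(a_2a_3-b_1^2)\ge4a_*(T/2-a_*)=16-2a_*^2\ge10.8 .
\]
So the least of the three values is at least $8$, and the least two have sum
at least $18.3$. By convexity, their terms in \eqref{eq:poisson} have at most
the sum obtained for the values $8$, $10.3$, $13.7$. Next,
$a_1a_2\ge a_1a_3\ge a_3(T-a_3)/2\ge4$. Hence $F[(0,2,0)]$ and $F[(0,0,2)]$
are at least $16-4b_*^2\ge13$. Finally, $2|b_j|\le T-8.9425+1.5a_j$ and
$a_j\le T/2$ allow us to take $\lambda=1.875\,T-8.9425<4.91$.

Thus, with $p:=e^{-\pi\gamma/\Delta}$,
\[
  \Theta\le(2u^3\Delta)^{-1/2}
  \bigl(1+10p^8+2p^{10.3}+6p^{13}+26e^{-6\pi\gamma/\lambda}\bigr).
\]
The right side decreases in $\Delta$ for $\Delta\le9.85$, because
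$(80p^8+20.6p^{10.3}+78p^{13})\,\pi\gamma/\Delta<1/2$ there. So we may replace
$\Delta$ by $4T/3$. Call the resulting bound $2+f(T)$. Each of its five
summands is convex on $[6.575,7.3875]$, and
\[
  f(6.575)<0.0563,\qquad f(6.9)<0.0281,\qquad f(7.3875)<0.0081 .
\]
The tangent to the right side of \eqref{eq:Emiddle} at $6.575$ has values at
least $0.0577$ and $0.029$ at the ends of $[6.575,6.9]$. The tangent at
$7.175$ has values at least $0.032$ and $0.015$ at the ends of
$[6.9,7.3875]$. Hence $E>f(T)\ge\Theta-2$ throughout.
\end{proof}

\begin{proposition}\label{prop:large}
If $\delta(Y)=\delta_0$ and $\Delta\ge9.85$, then $\theta(X+itY)\ne0$ for all
$X$ and all $t\ge1$.
\end{proposition}

\begin{proof}
Write $\vartheta(x):=\theta_3(ix)$. By Poisson summation, a Gaussian sum over
a coset of a lattice is at most the sum over the lattice itself. Let $v$ be a
shortest vector and $\nu:=Y[v]$.

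Suppose first that $\nu\le0.6$. We split the series into rows parallel to~$v$.
By Jacobi's product formula, the row through the origin has modulus at least
$\theta_4(it\nu)$. The other rows have total modulus at most
$\vartheta(t\nu)(\Theta'-1)$, where $\Theta'$ is the Gaussian sum of the
lattice projected along~$v$, taken at $t=1$. The ratio
$\theta_4(ix)/\vartheta(x)$ increases with~$x$. So it suffices to show that
$\theta_4(i\nu)/\vartheta(\nu)>\Theta'-1$.

The projected lattice has minimum at least $\delta_0/\nu$. The Gaussian sum of
a reduced binary form is even and convex in the off-diagonal entry, and
decreasing in the diagonal entries. So for a given minimum it is largest for
the hexagonal lattice. This gives $\Theta'-1\le6.05\,e^{-\pi\delta_0/\nu}$. On
the other hand,
\[
  \frac{\theta_4(i\nu)}{\vartheta(\nu)}=\frac{\theta_2(i/\nu)}{\vartheta(1/\nu)}
  \ge1.97\,e^{-\pi/(4\nu)} .
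\]
The claim follows, since $e^{\pi(\delta_0-1/4)/0.6}>3.17>6.05/1.97$.

Now let $\nu\ge0.6$. Take a sublattice of rank two with determinant
$\delta_0$. Its minimum $\nu'$ satisfies
$0.6\le\nu'\le(4\delta_0/3)^{1/2}<0.7924$. Summing over rows and layers gives
\[
  \Theta\le\vartheta(\nu')\,\vartheta(\delta_0/\nu')\,\vartheta(\det Y/\delta_0).
\]
The product of the first two factors equals
$\delta_0^{-1/2}\vartheta(1/\nu')\vartheta(\nu'/\delta_0)$. The function
$2e^{-\pi/\nu'}+2e^{-\pi\nu'/\delta_0}$ is convex in $\log\nu'$ on our
interval and is less than $0.04807$ at its ends. The remaining nonconstant
terms of $\vartheta(1/\nu')\vartheta(\nu'/\delta_0)$ have sum less than
$0.00043$. So the product is less than $1.5281$. Since
$\det Y/\delta_0=u\Delta/4>0.5974$, the third factor is less than $1.3073$.
Thus $\Theta<2$, and $|\theta(X+itY)-1|<1$ for $t\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
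Let $\theta(\tau)=0$ and $\delta(\im\tau)\ge\delta_0$. Write $\tau=X+itY$ with
$t\ge1$ and $\delta(Y)=\delta_0$, and choose an obtuse superbase for~$Y$.
Proposition~\ref{prop:large} shows that $\Delta<9.85$.
Proposition~\ref{prop:middle} and Lemma~\ref{lem:convex} then show that
$T<6.575$. So $Z\in\Pi$.

By Lemmas~\ref{lem:hull} and~\ref{lem:nine}, $Y$ is a convex combination of
strictly admissible matrices and of~$Y_0$, which is admissible by
Proposition~\ref{prop:bcc}. If $Y\ne Y_0$ or $t>1$, then $tY$ exceeds a convex
combination of admissible matrices by a positive definite matrix. This
contradicts Lemma~\ref{lem:convex}. Hence $\im\tau=Y_0$, and
Proposition~\ref{prop:bcc} shows that $\tau$ has the stated form. Conversely,
$\theta(\tau_0)=0$ and $\delta(Y_0)=\delta_0$, and both properties are
preserved by the stated transformations.
\end{proof}

\end{document}
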